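\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathcal R}
\newcommand{\TV}{\mathrm{T.V.}}
\newcommand{\Lone}{\mathbf L^1}

\title{BV stability and almost first order convergence\\
for a conservative scheme on the Lax-Friedrichs grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an explicit, deterministic and conservative difference scheme,
with a fixed finite stencil and a fixed mesh ratio, whose solutions have
uniformly bounded total variation. It applies to every strictly hyperbolic
system with genuinely nonlinear or linearly degenerate fields, and to all data
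of small variation. Its $\Lone$ distance from the entropy solution is
$O(\Delta x\,|\log\Delta x|)$. Thus the resonance responsible for the BV
instability of the Lax-Friedrichs and Godunov schemes can be avoided by a fully
discrete conservative method. The order of convergence is twice the one known
for the Glimm scheme, and is optimal up to the logarithm.
\end{abstract}

\section{Introduction}
Let
\begin{equation}\label{system}
 u_t+f(u)_x=0,\qquad u(0,\cdot)=\bar u,
\end{equation}
be a strictly hyperbolic system of $m$ conservation laws on the line, each
characteristic field being genuinely nonlinear or linearly degenerate. When
$\bar u$ has small total variation there is an entropy solution $S_t\bar u$,
which depends Lipschitz continuously on $\bar u$ in $\Lone$
\cite{Glimm,BLY,Book}. Uniform BV bounds and convergence are known for several
ways of approximating it: the Glimm scheme \cite{Glimm,Liu}, front tracking
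\cite{Book}, vanishing viscosity \cite{BB} and the semidiscrete upwind scheme
\cite{Bianchini}. None of these is a conservative difference scheme, discrete in
both space and time.

For such schemes there is an obstruction, pointed out by Serre \cite{Serre}. A
shock whose speed is nearly rational resonates with the grid and sheds
oscillations in the other families. Baiti, Bressan and Jenssen proved that this
makes the discrete shock profiles of the Lax-Friedrichs scheme discontinuous in
BV with respect to their speed \cite{BBJ1}, and that it can make the variation of
a Godunov approximation arbitrarily large \cite{BBJ2}. They took the latter
example as an indication that a priori BV bounds cannot in general hold for
finite difference schemes. Convergence results for conservative schemes have
instead relied on special structure, as for isentropic gas dynamics \cite{DCL}
and straight line systems \cite{LT,BJ}, or on assumptions about the computed
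solution \cite{BCS,LY}.

Here we show that the obstruction can be removed. We work with one vector $u^n_j$
at each grid point $(n\Delta t,j\Delta x)$, and with any fixed mesh ratio
satisfying the CFL condition
\begin{equation}\label{CFL}
 \frac{\Delta t}{\Delta x}\,|\lambda_i(0)|<1,\qquad i=1,\dots,m,
\end{equation}
where $\lambda_i$ are the characteristic speeds and the data are close to $0$.
The Lax-Friedrichs scheme performs two independent computations on the two
sublattices of this grid. We couple them. For $j+n$ odd, $u^n_j$ stands for an
average over $[(j-1)\Delta x,(j+1)\Delta x]$, and for $j+n$ even it stands for a
point value. The averages obey
\begin{equation}\label{LF}
 u^{n+1}_j=\frac12\big(u^n_{j+1}+u^n_{j-1}\big)
 -\frac{\Delta t}{2\Delta x}\big(F^n_{j+1}-F^n_{j-1}\big),
 \qquad j+n\ \text{even}.
\end{equation}
The numerical fluxes $F^n_j$ and the new point values are explicit functions of a
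bounded number of neighboring values. These functions depend only on $f$ and on
the mesh ratio. If $u^\Delta$ is the piecewise constant function defined by the
$u^n_j$, our result (Theorem~\ref{main}) is that, for all $t\ge0$,
\begin{align}
 \TV\{u^\Delta(t)\}&\le C\,\TV\{\bar u\},\label{bv}\\
 \big\|u^\Delta(t)-S_t\bar u\big\|_{\Lone}
 &\le C\,\TV\{\bar u\}\,\Delta x\,\log\Big(2+\frac t{\Delta t}\Big).\label{rate}
\end{align}
Nothing is assumed about the structure of the solution or about the computed
values.

We know of no earlier conservative scheme on a fixed grid, with a fixed mesh
ratio, for which (\ref{bv}) has been proved for general systems. The estimate
(\ref{rate}) should be compared with the bound
$o(\sqrt{\Delta x}\,|\log\Delta x|)$ for the Glimm scheme \cite{BM}, with the
bound $O(\sqrt\eps\,|\log\eps|)$ for vanishing viscosity \cite{BY}, and with the
order $1/2$, which monotone schemes cannot exceed even for a scalar equation
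\cite{Sabac}. We stress that our result does not decide whether the
Lax-Friedrichs scheme itself converges. Also, our numerical flux is
discontinuous, as are the fluxes of ENO schemes.

Most ingredients of the scheme have precedents. Point values are carried together
with averages in van Leer's scheme V \cite{vanLeer}. Discontinuities are
reconstructed inside cells by Harten \cite{Harten}, by Despr\'es and
Lagouti\`ere \cite{DL} and, for gas dynamics, by Aguillon \cite{Aguillon}. The
reservoir method \cite{ADLL} also records the progress of waves through a cell.
We decompose jumps as Roe does \cite{Roe}, and let waves pass through each other
linearly as LeVeque does \cite{LeVeque}. The proof follows Glimm's method of
interaction functionals and uses Bressan's error formula \cite{Book}. What is new
is a pair of local rules, for splitting and for cancelling fronts, together with
functionals that control everything the grid forgets.

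\section{Outline of construction}
This section is motivation only, and is not used in the proofs. Take cells of
unit length.

Suppose a shock of strength $\sigma$ lies at relative position $\theta$ in a cell.
The cell average is on the chord joining the two states, at a distance of order
$\theta(1-\theta)\sigma^2$ from the shock curve. A scheme that knows only averages
interprets this distance as waves of the other families (compare \cite{ZR}). The
distance keeps changing as the shock moves across the grid, and so the shock keeps
emitting. This is the source of the resonance in \cite{BBJ1}.

If the values at the two ends of the cell are known as well, they determine the
jump, and the average determines $\theta$. An isolated shock can then be moved
with no error at all. In general, the two end values and the average determine one
strength and one position for each family. Information is lost when two fronts of
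one family, of sizes $y$ and $z$, enter the same cell and are replaced by a single
front at their barycenter. This creates new waves of size $O(yz)$ and an $\Lone$
error $O(\min(y,z))$.

If fronts only merge, both costs are easy to sum. For a convex function $G$ with
$G(0)=0$, the quantity $-\sum G(|\sigma_\alpha|)$ drops at each merger by
\[
 \psi(y,z)=G(y+z)-G(y)-G(z).
\]
The choice $G(y)=y^2/2$ controls $\sum yz$. The choice $G(y)=y\log y$ controls
$\sum\min(y,z)$ with the loss of one logarithm. This is the familiar observation
that an element lies in the smaller of two merging sets only logarithmically many
times.

Rarefaction fronts, however, have to be split, or the limit would violate the
entropy condition. Splitting undoes merging, and an endless alternation of the two
would again emit waves forever. To exclude this we split a front only when it is
much larger than its neighbors, and we put the two halves at distance $2$. For
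rarefaction fronts we then use
\[
 \sum_\alpha G(\sigma_\alpha)
 +2\sum_{\{\alpha,\beta\}}\psi(\sigma_\alpha,\sigma_\beta)\,
 \big(2-|x_\alpha-x_\beta|\big)^+ .
\]
A splitting lowers the first sum. A merger raises the first sum, but lowers the
second term by at least twice as much. The motion of the fronts lowers the second
term, because rarefaction fronts move apart unless other waves lie between them.
Intervening waves of other families leave quickly. Intervening shocks of the same
family might stay, so we force nearby fronts of opposite sign to cancel at a
definite rate.

\section{The scheme}\label{scheme}
We assume that $f$ is smooth near $0\in\mathbb R^m$. From now on lengths are
measured in units of $2\Delta x$ and times in units of $\Delta t$, and $f$ is
rescaled accordingly. Then (\ref{CFL}) becomes $|\lambda_i(0)|<1/2$. The cells at
time $n$ are the intervals $[k,k+1]$ with $k\in n/2+\mathbb Z$. We write $w_k$ for
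the point value at $k$ and $v_k$ for the average on $[k,k+1]$. Initially
\[
 w_k=\bar u(k-),\qquad v_k=\int_k^{k+1}\bar u\,dx .
\]

For $w,w'$ near $0$ the matrix
$A(w,w')=\int_0^1Df\big(w+\theta(w'-w)\big)\,d\theta$ satisfies
\begin{equation}\label{roe}
 f(w')-f(w)=A(w,w')\,(w'-w).
\end{equation}
It has eigenvalues $s_1<\dots<s_m$ in $(-1/2,1/2)$ and unit eigenvectors
$e_1,\dots,e_m$, all smooth and symmetric functions of $(w,w')$. Put
$r_i=e_i(0,0)$. In a genuinely nonlinear family we choose the orientation so that
$D\lambda_i(0)\cdot r_i>0$.

\paragraph{Reconstruction}
In the cell $[k,k+1]$ write
\begin{equation}\label{ab}
 v_k-w_k=\sum_ia_i\,e_i(w_k,w_{k+1}),\qquad
 w_{k+1}-v_k=\sum_ib_i\,e_i(w_k,w_{k+1}).
\end{equation}
For each $i$ and each sign $\pm$, let $a=a_i^\pm$ and $b=b_i^\pm$, where
$y^\pm=\max(\pm y,0)$. If $a+b>0$ we place in the cell a \emph{front} $\alpha$ with
strength, position, direction and speed
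\[
 \sigma_\alpha=\pm(a+b),\quad x_\alpha=k+\frac b{a+b},\quad
 e_\alpha=e_i(w_k,w_{k+1}),\quad s_\alpha=s_i(w_k,w_{k+1}).
\]
We call $(i,\pm)$ the \emph{type} of the front and $(a,b)$ its \emph{weights}. A
cell has at most one front of each type. A positive front of a genuinely nonlinear
family is called a \emph{rarefaction front}.

By (\ref{ab}), the jumps $\sigma_\alpha e_\alpha$ of the cell add up to
$w_{k+1}-w_k$, and the function
$w_k+\sum_\alpha\sigma_\alpha e_\alpha\mathbf 1_{x>x_\alpha}$ has average $v_k$
on it. These functions fit together to form a step function $W$ on the line, with
$W_x=\sum_\alpha\sigma_\alpha e_\alpha\delta_{x_\alpha}$. One time step consists
of four operations on $W$. The first three are done simultaneously for all fronts.

\paragraph{1. Transport}
Move each front to $x_\alpha+s_\alpha t$, $0\le t\le1$, without changing its jump.
Call the resulting function $W(t)$.

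\paragraph{2. Splitting}
Let $M=10^6$. After transport, a rarefaction front $\alpha$ is \emph{dominant} if
$\sigma_\beta\le\sigma_\alpha/M$ for every other front $\beta$ of the same type
with $|x_\beta-x_\alpha|\le4$. Replace each dominant front by two fronts with
strength $\sigma_\alpha/2$ and direction $e_\alpha$, located at $x_\alpha\pm1$.

\paragraph{3. Cancellation}
After splitting, consider each pair of fronts $\alpha,\beta$ of one family $i$
with $\sigma_\alpha>0>\sigma_\beta$ and $|x_\alpha-x_\beta|\le10$. Put
$\gamma=\frac1{50}\min(\sigma_\alpha,|\sigma_\beta|)$ and add to $W_x$ the four
\emph{auxiliary jumps}
\begin{equation}\label{aux}
 \gamma\Big(-\delta_{x_\alpha}+\delta_{x_\beta}
 +\tfrac13\delta_{2x_\alpha-x_\beta}-\tfrac13\delta_{2x_\beta-x_\alpha}\Big)r_i .
\end{equation}

\medskip
\noindent Splitting and cancellation each add to $W_x$ measures with zero total
mass. We let each of them change the function only within the convex hull of its
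support. Call the outcome $\widetilde W$.

\paragraph{4. Projection}
The new cells are $[l,l+1]$ with $l\in(n+1)/2+\mathbb Z$, and the new data are
\[
 w'_l=\widetilde W(l-),\qquad v'_l=\int_l^{l+1}\widetilde W\,dx .
\]
Accordingly, a jump of $\widetilde W$ is said to lie in this new cell if its
position is in $[l,l+1)$.

\medskip
Two elementary facts will be used repeatedly. Since $|s_\alpha|<1/2$, transport
takes a front of $[k,k+1]$ into one of the two new cells that overlap it. In
particular, \emph{transport never reverses the order of the cells occupied by two
fronts}. Next, after splitting, an interval of length $20$ contains fronts coming
from at most $24$ old cells. Hence \emph{a front takes part in at most $50$ of the
pairs in operation~3}.

\begin{proposition}\label{conservative}
The averages satisfy
\[
 v'_{k-1/2}=\tfrac12(v_{k-1}+v_k)-(F_k-F_{k-1}),
\]
which is (\ref{LF}) in the present units. Both $F_k$ and $w'_{k+1/2}$ are fixed
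functions of the data in the cells at distance at most $30$ from $k$. They differ
from $f(w_k)$ and $w_k$, respectively, by at most a constant times the oscillation
of these data.
\end{proposition}

\begin{proof}
During transport $W_t+\Phi_x=0$, where $\Phi$ is a step function with jumps
$s_\alpha\sigma_\alpha e_\alpha$ at the fronts. By (\ref{roe}) these jumps add up
to $f(w_{k+1})-f(w_k)$ over the cell $[k,k+1]$. No front of another cell reaches
the midpoint $k+1/2$. We may therefore take
\[
 \Phi(t,k+\tfrac12)=f(w_k)+\sum_{\alpha\text{ of the cell}}
 s_\alpha\sigma_\alpha e_\alpha\mathbf 1_{k+1/2>x_\alpha+s_\alpha t}.
\]
The measure added by a splitting, and the measure (\ref{aux}), have zero mass and
zero first moment. Each thus changes $W$ by the derivative of a continuous function
that vanishes outside the convex hull of its support. Let $\Pi$ be the sum of these
functions. The asserted identity holds with
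\[
 F_k=\int_0^1\Phi(t,k+\tfrac12)\,dt-\Pi(k+\tfrac12)
 +\frac12\int_{k+1/2}^{k+1}W\,dx-\frac12\int_k^{k+1/2}W\,dx .
\]
The remaining statements follow from the ranges of the four operations.
\end{proof}

\begin{proposition}\label{profiles}
Let $\bar u$ consist of one small admissible shock or contact discontinuity
$(u^-,u^+)$, with any speed and any position. Then the scheme produces the exact
point values and the exact averages of the solution at every time step.
\end{proposition}

\begin{proof}
By the Rankine-Hugoniot condition and (\ref{roe}), $u^+-u^-=\sigma e_i(u^-,u^+)$
and the speed is $s_i(u^-,u^+)$. If the jump is at $k+\theta$, then
$a_i=(1-\theta)\sigma$ and $b_i=\theta\sigma$, so the reconstruction is exact. The
only front is not a rarefaction front. Operations 2 and 3 therefore do nothing.
\end{proof}

So discrete shock profiles exist for all speeds. They are a linear ramp for the
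averages and a step for the point values. In contrast with \cite{BBJ1}, they depend
on the shock only through $u^\pm$, and this dependence is Lipschitz continuous in
BV.

\section{Estimates on one time step}\label{step}
In this section the data are constant outside a bounded interval, so that there are
finitely many fronts. We assume
\[
 |w_k|\le\delta,\qquad V:=\sum_\alpha|\sigma_\alpha|\le\delta,
\]
with $\delta$ small. Positive constants $C,c$ depend only on $f$ and on the mesh
ratio. A prime denotes a quantity at the next time level. Clearly $V'\le CV$.

We follow the list of fronts through the step:
\[
 \A\ \xrightarrow{\ \text{transport}\ }\ \A^1\
 \xrightarrow{\ \text{splitting}\ }\ \A^2\
 \xrightarrow{\ \text{merging}\ }\ \A^* .
\]
The last list is not computed by the scheme. It is obtained from $\A^2$ by
replacing all fronts of one type in one new cell by a single front, with their total
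strength, located at their barycenter. Two fronts of $\A^2$ that have the same type
and lie in the same new cell form a \emph{merging pair}. All four lists have a
bounded number of fronts per unit length.

Let $\A'$ be the list actually reconstructed at the next time level. Both $\A^*$ and
$\A'$ have at most one front of each type in each new cell, and are described by
weights, which we set equal to zero for an absent front. We define
\[
 \rho=\sum_{\text{cells, types}}\big(|a'-a^*|+|b'-b^*|\big).
\]
The following quantities measure what happens during the step:
\begin{itemize}
\item $I=\sum|\sigma_\alpha\sigma_\beta|$, over the pairs in $\A$ that belong to
different families and are at distance at most $7$;
\item $\Gamma=\sum\min(\sigma_\alpha,|\sigma_\beta|)$, over the pairs in
operation~3;
\item for $\eta\ge0$,
\[
 D_\eta=\sum_{\text{merging pairs}}
 \frac{|\sigma_\alpha\sigma_\beta|}{\eta+|\sigma_\alpha|+|\sigma_\beta|}
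 +\sum_{\text{dominant fronts}}\frac{\sigma_\alpha^2}{\eta+\sigma_\alpha}\,;
\]
\item $E=I+\delta\Gamma+D_1$.
\end{itemize}
Two fronts of $\A$ of one family, with opposite signs and at distance at most $7$,
give rise to a pair in operation~3 with at least half their strengths. Hence
\begin{equation}\label{types}
 \sum_{\substack{\alpha,\beta\in\A\text{ of different types}\\
 |x_\alpha-x_\beta|\le7}}|\sigma_\alpha\sigma_\beta|\le C(I+\delta\Gamma)\le CE .
\end{equation}

\subsection{Estimates on the projection}
We first show that the scheme does to the fronts what the passage from $\A$ to
$\A^*$ does, up to errors that will turn out to be summable.

\begin{proposition}\label{projection}
We have
\begin{align}
 V'&\le V-\tfrac2{75}\Gamma+CE,\label{V}\\
 \rho&\le C(\Gamma+E),\label{rho}\\
 \|W'-W(1)\|_{\Lone}&\le C(\Gamma+E+D_0).\label{L1step}
\end{align}
\end{proposition}

\begin{proof}
Write the jumps of $\widetilde W$, namely the fronts of $\A^2$ and the auxiliary
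jumps, as $\sigma_\alpha e_\alpha$, with $e_\alpha=r_i$ for an auxiliary jump. If
$\alpha$ belongs to the family $i$ and lies in the new cell $[l,l+1)$, put
$e'_\alpha=e_i(w'_l,w'_{l+1})$. The main point is that
\begin{equation}\label{directions}
 \sum_\alpha|\sigma_\alpha|\,|e_\alpha-e'_\alpha|\le CE .
\end{equation}
The auxiliary jumps contribute at most $C\delta\Gamma$. Let $\alpha\in\A^2$ come
from the old cell $[k,k+1]$. Then
\[
 |e_\alpha-e'_\alpha|\le C\big(|w'_l-w_k|+|w'_{l+1}-w_{k+1}|\big).
\]
Each of these four states equals the state at $-\infty$ plus a sum of jumps. The
jump $\alpha$ itself drops out of both differences. So does any $\beta\in\A^2$ whose
old and new cells are both strictly to the left, or both strictly to the right, of
those of $\alpha$. Write $\beta\sim\alpha$ for the remaining fronts
$\beta\ne\alpha$. Then
\[
 |e_\alpha-e'_\alpha|\le C\sum_{\beta\sim\alpha}|\sigma_\beta|+C\Gamma ,
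\]
and it remains to sum $|\sigma_\alpha\sigma_\beta|$ over the pairs
$\beta\sim\alpha$. There are three cases.

If the types differ, the two fronts come from fronts of $\A$ at distance at most $4$,
since transport and splitting displace a front by less than $3/2$. Thus
(\ref{types}) applies.

If the types agree and one of the two is half of a dominant front $\kappa$, then the
other comes from $\kappa$ or from a front of $\A^1$ within distance $4$ of $\kappa$.
The product is at most $\sigma_\kappa^2$, and each $\kappa$ occurs a bounded number
of times. These pairs contribute at most $CD_1$.

If the types agree and neither front was split, they come from different old cells.
The order of their cells has not been reversed, so they lie in the same new cell and
form a merging pair. These pairs also contribute at most $CD_1$. This proves
(\ref{directions}).

Summing over the jumps in $[l,l+1)$, we have
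\[
 v'_l-w'_l=\sum(l+1-x_\alpha)\sigma_\alpha e_\alpha,\qquad
 w'_{l+1}-v'_l=\sum(x_\alpha-l)\sigma_\alpha e_\alpha .
\]
Let $\hat a_i=\sum(l+1-x_\alpha)\sigma_\alpha$ and
$\hat b_i=\sum(x_\alpha-l)\sigma_\alpha$, the sums being restricted to the family
$i$. By (\ref{directions}), the coefficients $a'_i,b'_i$ of (\ref{ab}) at the new time
satisfy
\begin{equation}\label{hat}
 \sum_{\text{cells},\,i}\big(|a'_i-\hat a_i|+|b'_i-\hat b_i|\big)\le CE .
\end{equation}

The sum of all $|\hat a_i|+|\hat b_i|$ is at most the total variation of the scalar
measures $\sum\sigma_\alpha\delta_{x_\alpha}$ of the $m$ families. Before operation~3
this is at most $V$. The first two terms of (\ref{aux}) remove a total strength
$2\Gamma/50$ from the fronts. They do not change the sign of any front, because a
front has at most $50$ partners. The last two terms add at most $\frac23\Gamma/50$.
With (\ref{hat}) this gives (\ref{V}).

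Let $a^*_+,a^*_-$ be the first weights of the two fronts of $\A^*$ of a given family
in a given cell. Up to the auxiliary jumps, whose total strength is at most $C\Gamma$,
we have $\hat a_i=a^*_+-a^*_-$. Moreover
\[
 (a^*_+-a^*_-)^\pm=a^*_\pm-\min(a^*_+,a^*_-).
\]
The minima add up to at most $\Gamma$, since opposite fronts of one family in one
cell form a pair in operation~3. The same holds for the second weights, and
(\ref{rho}) follows from (\ref{hat}).

Finally, $\|\widetilde W-W(1)\|_{\Lone}\le C(D_0+\Gamma)$. On each new cell we pass
from $\widetilde W$ to $W'$ in four moves, keeping the left value $w'_l$ fixed.
Replacing $e_\alpha$ by $e'_\alpha$ costs $CE$ in all, and deleting the auxiliary
jumps costs $C\Gamma$. Moving fronts of one type, with total size $\Sigma$, to their
barycenter $\bar x$ costs
\[
 \sum_\alpha|\sigma_\alpha|\,|x_\alpha-\bar x|
 \le\frac2\Sigma\sum_{\{\alpha,\beta\}}|\sigma_\alpha\sigma_\beta|,
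\]
which adds up to at most $2D_0$. Changing the weights from those of $\A^*$ to those
of $\A'$ costs $C\rho$, because the map
$(a,b)\mapsto(a+b)\mathbf 1_{x>b/(a+b)}$ is Lipschitz continuous from the positive
quadrant to $\Lone(0,1)$. This proves (\ref{L1step}).
\end{proof}

\subsection{Pairs of rarefaction fronts}
Denote by $\R$ the set of rarefaction fronts in a list. Let $p(y,z)$ be a symmetric
function with the following properties, on the range of the strengths that occur:
\begin{equation}\label{p}
 0\le p\le\Lambda\min(y,z),\qquad |\partial_yp|\le\Lambda,\qquad
 p(y,z)/y\ \text{ is nonincreasing in }y .
\end{equation}
For $R=2$ or $R=5$ we define
\[
 P_{p,R}=\sum p(\sigma_\alpha,\sigma_\beta)\,\big(R-|x_\alpha-x_\beta|\big)^+,
\]
the sum being over the unordered pairs in $\R$ that belong to one family.

\begin{lemma}\label{pairs}
With $P=P_{p,R}$ we have
\begin{align}
 P(\A^1)&\le P(\A)-c\sum\nolimits^{1}
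 p(\sigma_\alpha,\sigma_\beta)(\sigma_\alpha+\sigma_\beta)+C\Lambda E,\label{Pa}\\
 P(\A^*)&\le P(\A^2)-\sum\nolimits^{2}p(\sigma_\alpha,\sigma_\beta),\label{Pb}\\
 P(\A')&\le P(\A^*)+C\Lambda\rho .\label{Pc}
\end{align}
Here $\sum^1$ is over the pairs in $\R$ of one family whose distance in $\A^1$ is at
most $R-1$, and $\sum^2$ is over the merging pairs in $\R$.
\end{lemma}

\begin{proof}
Let the family $i$ be genuinely nonlinear. Since $s_i$ is smooth and symmetric, both
$s_i(w_k,w_{k+1})-\lambda_i(w_k)$ and $\lambda_i(w_{k+1})-s_i(w_k,w_{k+1})$ are equal
to
\[
 \tfrac12D\lambda_i(0)\cdot(w_{k+1}-w_k)+O(\delta)|w_{k+1}-w_k| .
\]
Each is therefore at least $c\sigma-C\sum|\sigma_\kappa|$, where $\sigma$ is the
strength of the front of type $(i,+)$ in the cell, or zero, and $\kappa$ runs over
the other fronts of the cell. Now let $\alpha,\beta\in\A$ have type $(i,+)$, with the
cell of $\alpha$ to the left of that of $\beta$. Adding over the cells from that of
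$\alpha$ to that of $\beta$, we obtain
\begin{equation}\label{diverge}
 s_\beta-s_\alpha\ge c(\sigma_\alpha+\sigma_\beta)-C\sum_\kappa|\sigma_\kappa| ,
\end{equation}
where $\kappa$ runs over the fronts of other types in those cells.

Put $d=x_\beta-x_\alpha\ge0$ and $d^1=d+s_\beta-s_\alpha$, so that $|d^1-d|<1$. The
pair contributes to neither $P(\A)$ nor $P(\A^1)$ unless $d<6$. In that case every
$\kappa$ in (\ref{diverge}) is within distance $7$ of $\alpha$. The increment
$(R-|d^1|)^+-(R-d)^+$ is always at most $(s_\beta-s_\alpha)^-$, and it is at most
$-(s_\beta-s_\alpha)$ when $|d^1|\le R-1$. Multiplying by
$p\le\Lambda\sigma_\alpha$ and using (\ref{diverge}) and (\ref{types}), we get
(\ref{Pa}).

To prove (\ref{Pb}), perform the mergers one cell at a time. The pairs inside the cell
disappear, and each of them contributed at least $p(\sigma_\alpha,\sigma_\beta)$. If
$\beta$ lies in another cell, the function $\varphi(x)=(R-|x-x_\beta|)^+$ is convex
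on the given cell. Let $\Sigma$ be the total strength and $\bar x$ the barycenter of
the merging fronts $\alpha$. By convexity and the last property in (\ref{p}),
\[
 p(\Sigma,\sigma_\beta)\varphi(\bar x)
 \le\frac{p(\Sigma,\sigma_\beta)}\Sigma\sum_\alpha\sigma_\alpha\varphi(x_\alpha)
 \le\sum_\alpha p(\sigma_\alpha,\sigma_\beta)\varphi(x_\alpha).
\]
So the terms involving $\beta$ do not increase.

The position of a front, as a function of its weights $(a,b)$, has derivatives bounded
by $1/(a+b)$. By the first two properties in (\ref{p}), each term of $P$ is thus a
$C\Lambda$-Lipschitz function of the weights. A given front enters a bounded number
of terms. This gives (\ref{Pc}).
\end{proof}

\subsection{Three interaction functionals}
For waves of different families we use a smooth version of Glimm's potential, of the
kind used in \cite{BB}. With $\ell\ge1$ to be chosen, and $i_\alpha$ denoting the
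family of $\alpha$, let
\[
 Q=\sum_{i_\alpha<i_\beta}|\sigma_\alpha\sigma_\beta|\,\chi(x_\alpha-x_\beta),\qquad
 \chi(d)=\int_{-\infty}^{d/\ell}e^{-|y|}\,dy .
\]
Next, for $\eta>0$, put
\[
 G(y)=\int_0^y\log\Big(1+\frac\xi\eta\Big)d\xi,\qquad
 \psi(y,z)=G(y+z)-G(y)-G(z)=\int_0^y\!\!\int_0^z\frac{d\zeta\,d\xi}{\eta+\xi+\zeta}.
\]
The function $\psi$ is concave in each variable and vanishes on the axes. It satisfies
(\ref{p}) with $\Lambda=L_\eta:=\log(1+CV/\eta)$, and $L_\eta$ also bounds $G'$ on the
range of the strengths. Using $\xi+\zeta\ge2\sqrt{\xi\zeta}$ for the upper bound, we
find
\begin{equation}\label{psi}
 \frac{yz}{\eta+y+z}\le\psi(y,z)\le2\sqrt{yz}\;\frac{y+z}{\eta+y+z}.
\end{equation}
The function $\min(y,z)$ satisfies (\ref{p}) with $\Lambda=1$. We define
\[
 H_\eta=\sum_{\alpha\in\R}G(\sigma_\alpha)+2P_{\psi,2}
 -\sum_{\alpha\notin\R}G(|\sigma_\alpha|),\qquad K=P_{\min,5}.
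\]
Observe that
\begin{equation}\label{sizes}
 0\le Q\le2V^2,\qquad|H_\eta|\le CL_\eta V,\qquad0\le K\le CV .
\end{equation}

\begin{proposition}\label{functionals}
If $\ell$ is large enough, depending only on $f$ and the mesh ratio, then
\begin{align}
 Q'-Q&\le-cI+C\delta(\Gamma+E),\label{Q}\\
 H'_\eta-H_\eta&\le-cD_\eta+CL_\eta(\Gamma+E),\label{H}\\
 K'-K&\le-c\sum_{\alpha\in\R}\sigma_\alpha^2+C(\Gamma+E+D_0).\label{K}
\end{align}
The constants do not depend on $\eta$, and the sum in (\ref{K}) refers to $\A$.
\end{proposition}

\begin{proof}
Let $J=\sum_{i_\alpha<i_\beta}|\sigma_\alpha\sigma_\beta|\,\chi'(x_\alpha-x_\beta)$,
computed on $\A$. The function $\chi'$ changes by a bounded factor over bounded
distances, uniformly in $\ell\ge1$. By strict hyperbolicity, transport lowers $Q$ by
at least $cJ$, with $c$ independent of $\ell$. Splitting and merging redistribute the
sizes $|\sigma_\alpha|$ of one family over bounded distances, preserving their sum and
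their barycenter. Since $|\chi''|\le\chi'/\ell$ almost everywhere, Taylor's formula
shows that they change $Q$ by at most $CJ/\ell$, with $C$ independent of $\ell$. We fix
$\ell$ so that this is at most $cJ/2$. Then $I\le CJ$. As in the proof of (\ref{Pc}),
$Q$ is a $C\delta$-Lipschitz function of the weights. Hence (\ref{Q}) follows from
(\ref{rho}).

We turn to $H_\eta$. By (\ref{Pa}), transport raises it by at most $CL_\eta E$.

Consider the splitting of a dominant front of strength $\sigma$. The sum of the $G$'s
drops by
\[
 \psi(\sigma/2,\sigma/2)\ge\frac14\,\frac{\sigma^2}{\eta+\sigma}.
\]
The two halves are at distance $2$, so they do not contribute to $P_{\psi,2}$ as a pair.
Dominant fronts of one family are more than $4$ apart, so the halves of different
dominant fronts do not contribute either. Each half can contribute together with at
most $9$ other fronts, all of strength at most $\sigma/M$. By (\ref{psi}), the increase
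of $2P_{\psi,2}$ is at most
\[
 2\cdot9\cdot4\,\psi(\sigma/2,\sigma/M)
 \le72\sqrt{\frac2M}\;\frac{\sigma^2}{\eta+\sigma}
 \le\frac18\,\frac{\sigma^2}{\eta+\sigma}.
\]
The net drop is at least $\frac18\sigma^2/(\eta+\sigma)$.

Now consider merging. Since $\psi$ is subadditive in each variable, the sum of the $G$'s
over $\R$ increases by at most $\sum^2\psi(\sigma_\alpha,\sigma_\beta)$. By (\ref{Pb}),
$2P_{\psi,2}$ drops by at least twice this amount. Fronts outside $\R$ are never split,
so at most two of one type lie in a new cell, and their merger lowers $H_\eta$ by exactly
$\psi(|\sigma_\alpha|,|\sigma_\beta|)$. By (\ref{psi}), splitting and merging together
lower $H_\eta$ by at least $D_\eta/8$. Passing from $\A^*$ to $\A'$ costs at most
$CL_\eta\rho$. This proves (\ref{H}).

For $K$ we use $\min(y,z)(y+z)\ge yz$. By (\ref{Pa}), transport lowers $K$ by at least
$c\sum^1\sigma_\alpha\sigma_\beta-CE$, where the sum is over the pairs at distance at
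most $4$ in $\A^1$. A rarefaction front $\alpha$ that is not dominant belongs to such a
pair with $\sigma_\alpha<M\sigma_\beta$. Hence
\[
 \sum_{\alpha\in\R}\sigma_\alpha^2\le2M\sum\nolimits^1\sigma_\alpha\sigma_\beta+2D_1 .
\]
Splitting a front of strength $\sigma$ raises $K$ by at most $C\sigma$, so all the
splittings raise it by at most $CD_0$. Merging does not raise $K$, and passing to $\A'$
costs at most $C\rho$. This proves (\ref{K}).
\end{proof}

\section{Variation of the approximate solutions}
We now indicate the time step by a superscript. The initial data satisfy
$V^0\le C\,\TV\{\bar u\}$.

\begin{proposition}\label{BV}
Let $\bar u$ be constant outside a bounded interval, and let
$\|\bar u\|_{\mathbf L^\infty}+\TV\{\bar u\}$ be sufficiently small. Then the scheme is
defined for all $n$, and
\begin{equation}\label{sums}
 V^n\le2V^0,\qquad\sum_{n\ge0}(\Gamma^n+E^n)\le CV^0 .
\end{equation}
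\end{proposition}

\begin{proof}
Let $\Upsilon=V+C_0(Q+H_1)$. For $\eta=1$ we have $L_1\le CV\le C\delta$. Under the
hypotheses of Section~\ref{step}, the estimates (\ref{V}), (\ref{Q}) and (\ref{H}) give
\[
 \Upsilon'-\Upsilon\le-\tfrac2{75}\Gamma+CE-cC_0(I+D_1)+CC_0\delta(\Gamma+E).
\]
Recall that $E=I+D_1+\delta\Gamma$. Choosing first $C_0$ large and then $\delta$ small,
we obtain
\begin{equation}\label{decrease}
 \Upsilon'-\Upsilon\le-c(\Gamma+E).
\end{equation}
By (\ref{sizes}) we may also assume that $|\Upsilon-V|\le V/3$, before and after the
step.

Suppose now that $|\bar u(-\infty)|+2V^0\le\delta$. The state at $-\infty$ never
changes, so the hypotheses of Section~\ref{step} hold at time $n$ whenever
$V^n\le2V^0$. If this is the case up to time $n$, then
\[
 V^{n+1}\le\tfrac32\Upsilon^{n+1}\le\tfrac32\Upsilon^0\le2V^0 .
\]
The first bound follows by induction. The second follows by summing (\ref{decrease}).
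\end{proof}

The same functional $H_\eta$, now with a small $\eta$, controls the $\Lone$ cost of
merging and splitting.

\begin{proposition}\label{logarithm}
Let $N\ge1$ and $C_1\ge1$. In the setting of Proposition~\ref{BV}, suppose that $\bar u$
is constant on each side of an interval of length $C_1N$. Then
\[
 \sum_{n<N}\Big(D_0^n+\sum_{\alpha\in\R^n}\sigma_\alpha^2\Big)\le CV^0\log(2+N),
\]
where $C$ also depends on $C_1$.
\end{proposition}

\begin{proof}
We may assume $V^0>0$. Take $\eta=V^0/N^2$, so that $L_\eta\le C\log(2+N)$ at every
step. Summing (\ref{H}) and using (\ref{sizes}) and (\ref{sums}), we find
\[
 \sum_{n<N}D^n_\eta\le CV^0\log(2+N).
\]
Each term of $D_0$ is either at most twice the corresponding term of $D_\eta$, or at
most $\eta$. The stencil is finite, so there are at most $CN$ such terms at each time
$n<N$. Hence
\[
 \sum_{n<N}D_0^n\le2\sum_{n<N}D^n_\eta+C\eta N^2\le CV^0\log(2+N).
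\]
The bound on the rarefaction fronts now follows by summing (\ref{K}).
\end{proof}

\section{Distance from the entropy solution}
We use the following facts from \cite{BLY,Book}. The entropy solutions form a semigroup
$S_t$ on an invariant domain that contains all functions with sufficiently small
supremum norm and total variation. It has finite speed of propagation and satisfies
\begin{equation}\label{semigroup}
 \|S_tu-S_tv\|_{\Lone}\le C\|u-v\|_{\Lone},\qquad
 \|S_tu-S_su\|_{\Lone}\le C\,\TV\{u\}\,|t-s| .
\end{equation}
(The theory is usually stated for data in $\Lone$, and extends to this setting by
finite propagation speed.) For a step function $u$ with finitely many jumps, and for
small $t$, the function $S_tu$ is obtained by solving the Riemann problems at the jumps.
If $t\mapsto W(t)$ is a path in the domain that is Lipschitz continuous in $\Lone$, then
\cite[Theorem~2.9]{Book}
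\begin{equation}\label{formula}
 \|W(1)-S_1W(0)\|_{\Lone}\le C\int_0^1\liminf_{\eps\to0+}
 \frac{\|W(t+\eps)-S_\eps W(t)\|_{\Lone}}\eps\,dt .
\end{equation}

\begin{proposition}\label{transport}
In the setting of Section~\ref{step},
\[
 \|W(1)-S_1W\|_{\Lone}\le C\Big(E+\sum_{\alpha\in\R}\sigma_\alpha^2\Big).
\]
\end{proposition}

\begin{proof}
Fronts that travel together can be separated by arbitrarily small shifts that respect
the order of their cells. This creates no new crossings between fronts of different
cells. By (\ref{semigroup}) we may therefore assume that the fronts have distinct
positions for almost every $t$.

Fix such a time. Let $\alpha$ be a front of the family $i$ that comes from the cell
$[k,k+1]$, and let $u^-,u^+$ be the values of $W(t)$ on its two sides. Put
\[
 \eps_\alpha=|u^--w_k|+|u^+-w_{k+1}| .
\]
We have $u^+-u^-=\sigma_\alpha e_i(w_k,w_{k+1})$. Hence the components of $u^+-u^-$ along
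the vectors $e_j(u^-,u^+)$, $j\ne i$, are $O(|\sigma_\alpha|\eps_\alpha)$. As functions
of $u^+$, these $m-1$ components have independent gradients. By (\ref{roe}), their common
zero set is the $i$-th Hugoniot curve through $u^-$. This curve therefore contains a
point $u^\sharp$ with
\[
 |u^\sharp-u^+|\le C|\sigma_\alpha|\eps_\alpha .
\]
The jump $(u^-,u^\sharp)$ has strength $\sigma_\alpha(1+O(\eps_\alpha))$ and speed
$s_\alpha+O(\eps_\alpha)$. If $\alpha\notin\R$, it is an admissible shock or a contact
discontinuity. If $\alpha\in\R$, its Riemann problem is solved by a rarefaction with
speeds $s_\alpha+O(\eps_\alpha+\sigma_\alpha)$, together with other waves of total size
$O(\sigma_\alpha^2)$. Solutions of Riemann problems depend Lipschitz continuously on
their data, locally in $\Lone$. So the contribution of $\alpha$ to the integrand in
(\ref{formula}) is at most
\[
 C|\sigma_\alpha|\eps_\alpha+C\sigma_\alpha^2\,\mathbf 1_{\alpha\in\R}.
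\]

Now $\eps_\alpha\le2\sum|\sigma_\beta|$, where $\beta$ runs over the other fronts of the
cell $[k,k+1]$ and over the fronts of other cells that have crossed $\alpha$. The pairs of
different types are controlled by (\ref{types}). Two fronts of the same type that have
crossed lie in the same new cell after transport, since the order of their cells cannot
be reversed. Either they form a merging pair, or one of them is dominant and the product
of their strengths is at most the square of its strength. Hence
$\sum_\alpha|\sigma_\alpha|\eps_\alpha\le CE$, and (\ref{formula}) gives the result.
\end{proof}

Let $\bar u$ be as in Proposition~\ref{logarithm}, and let $W^n$ be the reconstruction at
time $n$. By (\ref{semigroup}), (\ref{L1step}) and Proposition~\ref{transport},
\begin{align*}
 \|W^N-S_NW^0\|_{\Lone}&\le C\sum_{n<N}\|W^{n+1}-S_1W^n\|_{\Lone}\\
 &\le C\sum_{n<N}\Big(\Gamma^n+E^n+D_0^n+\sum_{\alpha\in\R^n}\sigma_\alpha^2\Big).
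\end{align*}
Propositions~\ref{BV} and~\ref{logarithm} bound the last sum by $CV^0\log(2+N)$. Since
$\|W^0-\bar u\|_{\Lone}\le C\,\TV\{\bar u\}$, we obtain
\begin{equation}\label{compact}
 \|W^N-S_N\bar u\|_{\Lone}\le C\,\TV\{\bar u\}\log(2+N).
\end{equation}

It remains to treat data that are not constant outside a bounded interval. For an
interval $B$, let $\bar u_B$ agree with $\bar u$ on $B$ and be extended by its one-sided
limits at the ends of $B$. On a given bounded set and up to a given time, the scheme
produces the same values from $\bar u$ as from $\bar u_B$ if $B$ is large enough. So it is
defined for all $n$, and $V^n\le C\,\TV\{\bar u\}$ by Proposition~\ref{BV}.

Given $N$, partition the line into intervals of length $N$. Enlarge each of them to a
concentric interval $B$ of length $C_1N$. For a suitable fixed $C_1$, the restrictions of
$W^N$ and $S_N\bar u$ to the original interval do not change when $\bar u$ is replaced by
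$\bar u_B$. The intervals $B$ have bounded overlap, so
$\sum_B\TV\{\bar u_B\}\le C\,\TV\{\bar u\}$. Adding the estimates (\ref{compact}) for the
data $\bar u_B$ gives (\ref{compact}) for $\bar u$.

Finally, the array of point values and averages at time $n$ has total variation at most
$V^n$, by (\ref{ab}). The step function that it defines is within $CV^n$ of $W^n$ in
$\Lone$. Times between two steps are covered by (\ref{semigroup}). Returning to the
original units, we arrive at the following result.

\begin{theorem}\label{main}
Let $f$ be smooth near the origin. Assume that (\ref{system}) is strictly hyperbolic
there, and that each field is genuinely nonlinear or linearly degenerate. Fix a ratio
$\Delta t/\Delta x$ satisfying (\ref{CFL}). Then there are constants $\delta_0,C>0$ with
the following property.

For every $\Delta x>0$ and every $\bar u$ with
$\|\bar u\|_{\mathbf L^\infty}+\TV\{\bar u\}\le\delta_0$, the scheme of
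Section~\ref{scheme} is defined for all $n\ge0$. It has a fixed finite stencil and the
conservation form (\ref{LF}). The function $u^\Delta$, equal to $u^n_j$ for
$n\Delta t\le t<(n+1)\Delta t$ and $|x-j\Delta x|<\Delta x/2$, satisfies
\begin{align*}
 \TV\{u^\Delta(t)\}&\le C\,\TV\{\bar u\},\\
 \big\|u^\Delta(t)-S_t\bar u\big\|_{\Lone(\mathbb R)}
 &\le C\,\TV\{\bar u\}\,\Delta x\,\log\Big(2+\frac t{\Delta t}\Big)
\end{align*}
for all $t\ge0$.
\end{theorem}

\begin{remark}
A step function on the grid cannot approximate a rarefaction fan in $\Lone$ to better than
order $\Delta x$, so only the logarithm could be improved. On a bounded region of
space-time, the scheme reaches accuracy $\eps$ in $O(\eps^{-2}\log^2(1/\eps))$ local
operations. The known bound for the Glimm scheme leads to about $\eps^{-4}$ operations.
We have not tried to optimize the numerical constants in the scheme, and we make no claim
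about its efficiency on coarse grids.
\end{remark}

\begin{remark}
The hypothesis on the characteristic fields enters through the fact that a front is either
never split, or moves away from the other fronts of its type as in (\ref{diverge}). We do
not know whether the theorem extends to arbitrary strictly hyperbolic systems, or whether
the bound (\ref{bv}) can be achieved with a continuous numerical flux.
\end{remark}

\end{document}
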